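\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\UU}{\mathcal U}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\hf}{\tfrac12}
\newcommand{\thf}{\tfrac32}
\newcommand{\fhf}{\tfrac52}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{The spherical unitary dual of $SO^*(2N)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the spherical unitary dual of the Hermitian groups $SO^*(2N)$ for all $N$, and of the groups $Sp(n,n)$ and $Sp(n+1,n)$ for all $n$. The answer consists of three conditions on the multiplicities of the coordinates of the parameter, and it covers all singular and isolated representations. The Okounkov polynomials, which Sahi and Zhang identified with the eigenvalues of Shimura operators, enter the proof as the moments of a branching measure.
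\end{abstract}
\maketitle

\section{Introduction}

In this paper we find all unitary spherical representations of the Hermitian groups $SO^*(2N)$. To every Hermitian symmetric space G.~Shimura \cite{Sh} attached invariant differential operators whose eigenvalues, with suitable signs, are non-negative on the set $\UU$ of unitary spherical parameters. Sahi and Zhang \cite{SZ} identified these eigenvalues with Okounkov polynomials and studied the region where they are non-negative. That region is in general larger than $\UU$, whose determination they single out as an open problem. We use the same polynomials to solve the problem for $SO^*(2N)$, and along the way for $Sp(n,n)$ and $Sp(n+1,n)$.

Let $G$ be $SO^*(2N)$ or $Sp(n+m,n)$, of real rank $n$. Its irreducible spherical representations $J(x)$ are parametrized by $x\in\C^n$, up to permutations and sign changes. As in \cite{SZ}, we normalize $x$ so that the trivial representation corresponds to
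\begin{equation}\label{rho}
\rho=(\alpha+2n-2,\ldots,\alpha+2,\alpha).
\end{equation}
Here $\alpha=\hf$ for $SO^*(4n)$, $\alpha=\thf$ for $SO^*(4n+2)$, and $\alpha=m+\thf$ for $Sp(n+m,n)$. We call $x$ unitary if $J(x)$ is unitarizable. By a standard reduction (Section \ref{s:par}) it is enough to treat real $x$, and we may then assume that all $x_i\ge0$.

Write $\N=\{0,1,2,\ldots\}$. For $y\ge0$ let $g_x(y)$ be the number of times that $y$ occurs among $\pm x_1,\ldots,\pm x_n$. For any function $g:[0,\infty)\to\N$ put
\[
g_*(y)=\begin{cases}g(y)-1&\text{if $y\in\Z$ and $g(y)$ is odd},\\ g(y)&\text{otherwise}.\end{cases}
\]
An \emph{arc} of $g$ is an interval $(a,b)$ with $0\le a<b$, such that $b+a$ or $b-a$ is an even integer and $g_*(a)<g(b)$. We consider three conditions on an arc.
\begin{itemize}
\item[(U1)] $g(b)=g_*(a)+1$.
\item[(U2)] Either $b-a<1$, or else $a,b\in\hf+\Z$ and $b-a$ is odd.
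\item[(U3)] Each connected component of $(a,b)\setminus(\hf+\Z)$ contains an even number of the $x_i$.
\end{itemize}

\begin{theorem}\label{A}
Let $x$ be a real parameter for $SO^*(2N)$. Let $g$ be obtained from $g_x$ by adding $1$ at each point of $\thf+2\N$ if $N$ is even, and at each point of $\hf+2\N$ if $N$ is odd. Then $x$ is unitary if and only if every arc of $g$ satisfies {\rm(U1)--(U3)}.
\end{theorem}

We deduce this in Section \ref{s:end}, by theta lifting, from the case $m=0$ of the next result.

\begin{theorem}\label{B}
Let $x$ be a real parameter for $Sp(n+m,n)$, where $m=0$ or $1$, and let $g=g_x$. Then $x$ is unitary if and only if every arc of $g$ satisfies {\rm(U1)--(U3)}, with one exception: if $m=1$ and $g(\hf)=g(\thf)$, then {\rm(U2)} is not required of the arcs $(\hf,b)$.
\end{theorem}

This is part of Theorem \ref{main} below, which also gives a second form of the answer in terms of \emph{strings}
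\[
[k]+\nu=\{\nu-k+1,\ \nu-k+3,\ \ldots,\ \nu+k-1\}.
\]
We call $k$ the length and $\nu$ the center of this string. Here is a special case.

\begin{corollary}\label{C}
Let $x$ be a real parameter for $SO^*(2N)$ with no coordinate in $\hf+\Z$. Then $x$ is unitary if and only if it is, up to signs, a union of strings with centers in $[0,\thf)$, where for each $k$ the centers $\nu$ of the strings of length $k$ satisfy the following.
\begin{enumerate}
\item If one of them is $1+\eps$ with $\eps>0$, then no other has $|\nu-1|=\eps$, and an even number have $|\nu-1|<\eps$.
\item An even number of them exceed $\hf$, unless $k=1$ and $N$ is odd.
\end{enumerate}
\end{corollary}

The spherical unitary dual was determined by Kostant \cite{Kos} in real rank one, by Vogan \cite{Vo} for $GL(n)$, and by Barbasch \cite{Ba1,Ba2} for the complex and the split classical groups. There are results in rank two by Knapp and Speh \cite{KS}, and partial results for general classical groups by Bang-Jensen \cite{BJ}. The algorithm of \cite{ALTV} decides the unitarity of any given representation. For the families considered here we know of no earlier classification in arbitrary rank.

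Our main tool is restriction. If $x$ is unitary, then the spherical function $\Phi_x$, restricted to a smaller group, is the average of positive definite spherical functions with respect to a probability measure. The moments of this measure are Okounkov polynomials in $x$. We compute the measure for all real $x$, singular or not, by showing that it is given by a determinant in the doubled coordinates $x_i\pm\hf$. Reading off its support gives the following result. Let $x^\downarrow$ consist of the numbers $x_i-1$ with $x_i>1$, together with $\lfloor g_x(1)/2\rfloor$ zeros.

\begin{theorem}\label{D}
If $x$ is a real unitary parameter for $Sp(n+m,n)$, then $x^\downarrow$ is unitary for the group $Sp(n'+m+1,n')$ of the appropriate rank $n'$.
\end{theorem}

A sharper statement is Theorem \ref{res} below. By iterating it we reduce every obstruction to unitarity to a single inequality on small $K$-types (Theorem \ref{small}). In the other direction, the proof shows that all real unitary parameters of $Sp(n,n)$ arise from special unipotent representations by unitary induction, complementary series and passage to limits. The unitarity of special unipotent representations is quoted from \cite{BMSZ}.

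Several ideas come from earlier work. The construction of complementary series from strings follows Barbasch \cite{Ba2} and Mui\'c--Tadi\'c \cite{MT}. Theorem \ref{moment} is a form of Okounkov's integral representation \cite{Ok}. Discrete components of restrictions were found by analytic continuation in \cite{Ne,SV}. The operator in Section \ref{s:small} is of the kind used by Ciubotaru and Trapa \cite{CT}, and it plays the role that the reflection representation plays in \cite{Ci}.

\section{Preliminaries}

\subsection{Spherical parameters}\label{s:par}
We regard a parameter as a multiset in which signs are immaterial, and unions are unions of multisets. Put
\[
\hat x=(x_1+\hf,\ x_1-\hf,\ \ldots,\ x_n+\hf,\ x_n-\hf).
\]
The infinitesimal character of $J(x)$ is $\hat x$ for $SO^*(4n)$, it is $\hat x\cup\{0\}$ for $SO^*(4n+2)$, and it is $\hat x\cup\{1,\ldots,m\}$ for $Sp(n+m,n)$. It determines $x$.

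Let $\QQ_n$ be the algebra of even symmetric polynomials in $n$ variables. The parameter $x$ is unitary if and only if $\Phi_x$ is positive definite. The unitary parameters form a closed set on which $\operatorname{Re}x$ is bounded and the real polynomials of $\QQ_n$ take real values \cite[Ch.~IV]{He}.

Any parameter can be written as $x_0\cup\bigcup_{r>0}(ir+y_r)$ with $x_0$ and the $y_r$ real. By \cite[Theorem 16.10]{Kn} it is unitary if and only if $x_0$ is unitary for the smaller group of the same kind and each $y_r$ is unitary for the appropriate $GL(k,\mathbb H)$. The latter condition is known \cite{Vo}. In particular,
\begin{equation}\label{red}
x_0\cup\{ir_1,\ldots,ir_s\}\text{ is unitary}\iff x_0\text{ is unitary}
\end{equation}
for distinct $r_j>0$. We write $\UU_m$ for the set of all real unitary parameters of the groups $Sp(n+m,n)$, $n\ge0$.

\subsection{Intertwining operators}
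A string $S$ of length $k$ is the parameter of a spherical character $\chi_S$ of $GL(k,\mathbb H)$. We use $\times$ and $\rtimes$ for normalized parabolic induction. Thus $J(S\cup x)$ is the spherical subquotient of $\chi_S\rtimes J(x)$, and $[k]\cup x$ is unitary if $x$ is.

All standard intertwining operators will be normalized to fix the spherical vector. They depend rationally on the parameters, factor according to reduced decompositions, and are compatible with passing to subquotients of the inducing representation. Write $R(S,S')$ for the operator from $\chi_S\times\chi_{S'}$ to $\chi_{S'}\times\chi_S$, and put $(a)_l=a(a+1)\cdots(a+l-1)$.

\begin{fact}\label{facts}
\begin{enumerate}
\item \cite{OP} The eigenvalues of $R(\{t\},[k])$ on the $K$-types are $\pm(k+1-t)_l/(k+1+t)_l$, $l\in\N$.
\item \cite{Vo} For $0\le\nu<1$ the module $\chi_{[k]+\nu}\times\chi_{[k]-\nu}$ is irreducible and unitarizable. So $R([k]+\nu,[k]-\nu)$ is positive definite, and $R(S,S)=1$.
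\item \cite{Sa,Zh} For $Sp(k,k)$, the operator $B(\nu)$ from $\chi_{[k]+\nu}\rtimes1$ to $\chi_{[k]-\nu}\rtimes1$ has the eigenvalues
\[
\prod_{j=1}^k\frac{(k+\thf-j-\nu)_{\lambda_j}}{(k+\thf-j+\nu)_{\lambda_j}},\qquad \lambda_1\ge\cdots\ge\lambda_k\ge0 .
\]
So $B(0)=1$, and $B(\nu)$ is regular and invertible for $|\nu|<\thf$.
\end{enumerate}
\end{fact}

Two strings with endpoints $c\le d$ and $c'\le d'$ are \emph{linked} if $c-c'$ and $d-d'$ are integers which are both $\ge2$ or both $\le-2$.

\begin{lemma}\label{link}
If $S$ and $S'$ are not linked, then $R(S,S')$ is regular and invertible.
\end{lemma}

\begin{proof}
Either $c-c'\notin\Z$, or one of the strings, say $S$, lies in the interval $[c'-1,d'+1]$. In both cases $R(\{t\},S')$ is regular and invertible for every $t\in S$, by Fact \ref{facts}(1). Since $\chi_S$ is a subquotient of a product of the $\chi_{\{t\}}$, the operator $R(S,S')$ is a subquotient of a composite of these operators.
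\end{proof}

\subsection{Theta lifts}\label{s:theta}
Consider the dual pair $(SO^*(2N),Sp(L,L))$ with $L\ge N$. The theta lift of an irreducible unitary representation of $SO^*(2N)$ is non-zero and unitary \cite{Li1}. The trivial $K$-types have degree zero and correspond to each other, so spherical representations correspond to spherical ones \cite{Ho}. Lifting appends $1,2,\ldots,2L-N$ to the infinitesimal character \cite{Pr2}. Hence a unitary $J(x)$ lifts to $J(x\cup T_L)$, where
\[
T_L=\begin{cases}\{\thf,\tfrac72,\ldots,2L-N-\hf\}&\text{if $N$ is even},\\[2pt] \{\hf,\fhf,\ldots,2L-N-\hf\}&\text{if $N$ is odd}.\end{cases}
\]

\begin{proposition}\label{theta}
Let $x$ be real and let $L>N+\max x_i$. Then $x$ is unitary for $SO^*(2N)$ if and only if $x\cup T_L\in\UU_0$.
\end{proposition}

\begin{proof}
It remains to prove the ``if'' part. The enveloping algebra of the Siegel nilradical of $Sp(L,L)$ is the algebra of polynomials on quaternionic skew-Hermitian $L\times L$ matrices. The ideal of the matrices of rank $\le N$ annihilates the oscillator representation, and hence annihilates $J(x\cup T_L)$ for imaginary $x$. This property says that certain derivatives of the spherical function vanish at the identity. It is therefore polynomial in $x$, and holds for all $x$.

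So if $J(x\cup T_L)$ is unitary, it has rank $N'\le N<L$ in the sense of Howe. By Li's classification \cite{Li2}, an irreducible unitary representation of rank $N'<L$ is the lift of a unitary representation of $SO^*(2N')$. In our case that representation is spherical, say $J(x')$. The number $2L-N'$ must occur in the infinitesimal character of $J(x\cup T_L)$, which forces $N'=N$. Then $x'=x$.
\end{proof}

\section{Okounkov polynomials}

\subsection{The binomial formula}
Let $\alpha\ge\hf$. For a partition $\lambda$ with at most $n$ parts, let $P_\lambda(x;\alpha)\in\QQ_n$ be the Okounkov polynomial with $\tau=2$; see \cite{Ko} and \cite[Section 3]{SZ}. These polynomials form a basis of $\QQ_n$. The top degree term of $P_\lambda$ is $\mathsf J_\lambda(x_1^2,\ldots,x_n^2)$, where $\mathsf J_\lambda$ is the monic Jack polynomial. With $\rho$ as in \eqref{rho}, $P_\lambda$ vanishes at $\mu+\rho$ for all partitions $\mu\not\supseteq\lambda$, and up to a scalar it is the only element of $\QQ_n$ of degree $\le2|\lambda|$ that does so. Consequently
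\begin{equation}\label{stab}
P_\lambda(x_1,\ldots,x_n,\alpha;\alpha)=P_\lambda(x_1,\ldots,x_n;\alpha+2).
\end{equation}

Put $(a)_\lambda=\prod_i(a-2i+2)_{\lambda_i}$. In the usual coordinates $t_j$ on a Cartan subspace of $Sp(p,q)$, $p\ge q$, the spherical function has the following Taylor expansion at $t=0$:
\begin{equation}\label{binom}
\Phi_x(t)=\sum_\lambda\frac{c_\lambda\,P_\lambda(x;p-q+\thf)}{(2p)_\lambda\,(2q)_\lambda}\,\mathsf J_\lambda(\sinh^2t_1,\ldots,\sinh^2t_q).
\end{equation}
Here $c_\lambda\ne0$ depends only on $\lambda$. For $x=\mu+\rho$ this is the binomial formula for Jacobi polynomials \cite{OO}, \cite[Section 9]{Ko}. It extends to all $x$ because the Taylor coefficients of $\Phi_x$ are polynomials in $x$.

\subsection{A summation formula}
For an even polynomial $f$ in one variable, let $\Sigma f$ be the even polynomial such that
\begin{equation}\label{diff}
\Sigma f(z+\hf)-\Sigma f(z-\hf)=2zf(z),\qquad \Sigma f(0)=0 .
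\end{equation}
Write $\Delta(u)=\prod_{i<j}(u_j^2-u_i^2)$. For $u\in\C^{r+1}$ define a linear functional $\beta_u$ on $\QQ_r$ by
\begin{equation}\label{beta}
\beta_u\left(\frac{\det[f_j(z_i)]}{\Delta(z)}\right)=r!\,\frac{\det[\,1,\ \Sigma f_1(u_i),\ \ldots,\ \Sigma f_r(u_i)\,]}{\Delta(u)} .
\end{equation}
Then $\beta_u(1)=1$, and $u\mapsto\beta_u(H)$ is an element of $\QQ_{r+1}$ of degree at most $\deg H$. Suppose that $0\le u_1<\cdots<u_{r+1}$ have integer differences. Subtracting consecutive rows in \eqref{beta} gives
\begin{equation}\label{sum}
\beta_u(H)=\frac{r!}{\Delta(u)}\sum_z H(z)\,\Delta(z)\prod_i2z_i ,
\end{equation}
where $z_i$ runs over the points of $u_i+\hf+\Z$ between $u_i$ and $u_{i+1}$.

\begin{theorem}\label{moment}
For each $y\in\C^n$ there is a linear functional $\sigma_y$ on $\QQ_{n-1}$ such that $\beta_{\hat y}(H)=\sigma_y(H(y,\cdot))$ for all $H\in\QQ_{2n-1}$. For every $\alpha\ge\hf$ it satisfies
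\[
\sigma_y\bigl(P_\lambda(\,\cdot\,;\alpha+1)\bigr)=\frac{(2n-2)_\lambda}{(2n)_\lambda}\,P_\lambda(y;\alpha).
\]
\end{theorem}

\begin{proof}
Write $h\in\QQ_{n-1}$ as a polynomial in the power sums $p_2,p_4,\ldots,p_{2n-2}$. Substituting $p_{2k}(z)-p_{2k}(y)$ for $p_{2k}$ gives an element $H_y\in\QQ_{2n-1}$ with $H_y(y,\cdot)=h$. Put $\sigma_y(h)=\beta_{\hat y}(H_y)$. As a function of $y$ this lies in $\QQ_n$ and has degree at most $\deg h$.

Suppose that $y_n\ge\hf$ and that $y_i-y_{i+1}\in2+\N$ for all $i$. In the sum \eqref{sum} for $u=\hat y$, the variable between $y_i-\hf$ and $y_i+\hf$ must equal $y_i$. Hence
\[
\beta_{\hat y}(H)=\sum_w\omega(w)H(y,w),\qquad w_i\in\{y_{i+1}+1,\ldots,y_i-1\},
\]
where $\omega(w)$ is the probability distribution proportional to
\[
|\Delta(w)|\prod_jw_j\prod_{i,j}|y_i^2-w_j^2| .
\]
This proves the first assertion for such $y$, and these $y$ are Zariski dense.

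If $y=\mu+\rho$, then $w=\mu'+\rho'$ with $\mu'\subseteq\mu$, where $\rho'$ is the vector \eqref{rho} for $n-1$ and $\alpha+1$. So $\sigma_y(P_\lambda(\,\cdot\,;\alpha+1))$ vanishes at $\mu+\rho$ unless $\lambda\subseteq\mu$. It is therefore a multiple of $P_\lambda(y;\alpha)$.

To find the constant, scale $y$ to infinity and then let all $y_{i+1}/y_i\to0$. The ratios $w_i^2/y_i^2$ become independent, with densities proportional to $s^{2n-2i-1}(1-s)$ on $[0,1]$. The constant is the product of their $\lambda_i$-th moments, which are $(2n-2i)_{\lambda_i}/(2n-2i+2)_{\lambda_i}$.
\end{proof}

\subsection{An integral formula}
For $|\operatorname{Re}v|<\hf$ we have
\begin{equation}\label{int}
\Sigma f(v)=\int_0^\infty\left(\frac1{\cos2\pi v+\cosh2\pi s}-\frac1{1+\cosh2\pi s}\right)2s\sinh(2\pi s)\,f(is)\,ds .
\end{equation}
Indeed the right side equals
\[
\frac1{2i}\int_{i\R}\bigl(\tan\pi(v-z)+\tan\pi z\bigr)\,2zf(z)\,dz .
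\]
Moving the contour past the pole at $z=v\pm\hf$ shows that it continues to an entire solution of \eqref{diff}, of polynomial growth in vertical strips. Two such solutions differ by a periodic entire function of polynomial growth, which is constant and hence zero.

Let $v$ be real and $l\in\N$. By \eqref{diff} and \eqref{int}, the functional $f\mapsto(\Sigma f)^{(l)}(v)$ is given by a distribution of finite order in the real variable $z^2$. For $v=\hf$ one takes the boundary value of the contour integral. Away from finitely many points this distribution is a smooth density on $z^2<0$, which decays exponentially in $|z|$.

So for real $u$ the functional $\beta_u$ is given by a distribution in $z_1^2,\ldots,z_r^2$. When some $u_i^2$ coincide, the corresponding rows of \eqref{beta} are replaced by derivatives. We regard $\beta_u$ as a distribution on $\R^r$, the coordinates being the elementary symmetric functions $e_1,\ldots,e_r$ of the $z_i^2$.

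\begin{lemma}\label{unique}
Let $u$ be real, and let $\mu$ be a probability measure on $\R^r$ on whose support $\operatorname{Re}z$ is bounded. If $\int H\,d\mu=\beta_u(H)$ for all $H\in\QQ_r$, then $\mu=\beta_u$.
\end{lemma}

\begin{proof}
The exponential decay gives $\beta_u\bigl((\sum z_i^2)^k\bigr)=O(C^k(2k)!)$. Hence $\int e^{\delta|z|}d\mu<\infty$ for some $\delta>0$. Apply $\mu-\beta_u$ to $\sum_we^{\langle wz,\xi\rangle}$, the sum being over permutations and sign changes. The result is holomorphic in $\xi$ in a tube around $\R^r$, and its Taylor series at $0$ vanishes, so it is zero. Integrating against polynomials times Gaussians in $\xi$, we find that $\mu-\beta_u$ kills $Hh^l$ for all $H\in\QQ_r$ and $l\ge1$, where $h=\exp\sum z_i^2$.

The map $(h,e_1h,\ldots,e_rh)$ embeds $\R^r$ in $\R^{r+1}$ and is bounded on the support of $\mu-\beta_u$. The image of $h\cdot(\mu-\beta_u)$ under this map is a compactly supported distribution that kills all polynomials. So it vanishes, and $\mu=\beta_u$.
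\end{proof}

\begin{lemma}\label{supp}
Let $y$ be a real parameter containing $0$, and put $g=g_y$. Let $y'$ be either $y^\downarrow$, or $(y\setminus\{t\})^\downarrow$ for some $t\in(1,\thf]$ with $g(t)=g(2-t)+1$. Then the support of $\beta_{\hat y}$ contains a point $y\cup y'\cup\{is_1,\ldots,is_e\}$ with distinct $s_j>0$.
\end{lemma}

\begin{proof}
The multiplicity function of $\hat y$ is $\hat g(v)=g(v+\hf)+g(|v-\hf|)$. By the \emph{diagram} of a multiplicity function $\hat g$ we mean the set of pairs $(v,l)$ with $v\ge0$ and $0\le l<\hat g(v)$, where $l$ is even if $v=0$. Let $D$ be the diagram for $\hat y$. Up to a non-zero constant, the right side of \eqref{beta} is the determinant with the rows
\[
\bigl(\delta_{l0},\ (\Sigma f_1)^{(l)}(v),\ \ldots,\ (\Sigma f_r)^{(l)}(v)\bigr),\qquad(v,l)\in D .
\]
For $v\le\hf$ denote a row of this form by $b_{v,l}$; note that $b_{0,l}=0$ for odd $l$. For $v>\hf$ let $b_{v,l}$ have the entries $0$ and $(2zf_j)^{(l)}(v-\hf)$. By \eqref{diff}, the row indexed by $(v,l)$ is the sum of $\pm b_{|v'|,l}$ over all $v'\in v-\N$ with $v'>-\hf$. Expanding the determinant, we get
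\[
\beta_{\hat y}=\sum\nolimits_{D'}c_{D'}\beta_{D'} .
\]
Here $D'$ is obtained from $D$ by moving pairs $(v,l)$ to $(|v'|,l)$, and $\beta_{D'}$ is the distribution formed from the rows $b_{v,l}$ with $(v,l)\in D'$.

If $y'=y^\downarrow$ put $D_0=D$. Then $c_{D_0}\ne0$ by triangularity. In the second case put $l=\hat g(\thf-t)=\hat g(t-\hf)-1$, which is even if $t=\thf$. Let $D_0$ be obtained from $D$ by moving $(t-\hf,l)$ to $(\thf-t,l)$. This is again a diagram. The row $(t-\hf,l)$ has only one term indexed by $D_0$, and the complementary minor is triangular. So again $c_{D_0}\neq0$.

Let $P$ be a point with the following coordinates: $v-\hf$ for each $(v,l)\in D_0$ with $v>\hf$; then $\lfloor\hat g(\hf)/2\rfloor$ zeros; and finally distinct $is_j$ with $s_j>0$. It has the form stated in the lemma.

Suppose that $\beta_{D'}$ occurs in the expansion and has $P$ in its support. The set $D'$ contains all the pairs $(\hf,l)\in D$. For odd $l$ the entries of $b_{1/2,l}$ are $0$ and $l\,f_j^{(l-1)}(0)$, so these rows use up the zero coordinates of $P$. The other rows with $v\le\hf$ are supported on the imaginary axis. Hence $D'$ and $D_0$ have the same number of pairs over each $v>\hf$. Since pairs move only within their class $\pm v+\Z$, the same is true for $v\le\hf$. The sum of the $l$ is also the same for $D'$ and $D_0$. But among the sets with given numbers of pairs over each $v$, the diagram is the only one with the least sum. Thus $D'=D_0$.

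It remains to see that $\beta_{D_0}\ne0$ near a suitable $P$. At the real coordinates of $P$ the derivatives are absorbed by the factor $\Delta(z)$. What is left is a density in the $s_j$. Up to a non-vanishing factor, it is the determinant of the remaining rows with $v\le\hf$. By \eqref{int}, after a triangular change these rows are the successive derivatives in $c$ of
\[
\left(1,\ \frac1{c+\cosh2\pi s}-\frac1{1+\cosh2\pi s}\right)
\]
at distinct points $c=\cos2\pi v$. They are linearly independent, and since $0\in y$ one of them has first entry $1$. So the determinant is a non-zero analytic function of the $s_j$.
\end{proof}

\section{Restriction of spherical functions}

We can now prove Theorem \ref{D} in the form that we need.

\begin{theorem}\label{res}
Let $x\in\UU_m$. Let $x'$ be either $x^\downarrow$, or $(x\setminus\{t\})^\downarrow$ for some $t\in(1,\thf]$ with $g_x(t)=g_x(2-t)+1$. Then $x'\in\UU_{m+1}$. If $m=1$, and if $t\ne\thf$ in the second case, then also $x'\in\UU_0$.
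\end{theorem}

\begin{proof}
We may replace $x$ by $x\cup\{0\}$, which is unitary and gives the same $x'$. Let $n$ be the number of coordinates of the new $x$.

Restrict $\Phi_x$ to $G'=Sp(n+m,n-1)$; this amounts to setting $t_n=0$. By the Bochner--Godement theorem the restriction is $\int\Phi'_z\,d\mu(z)$, where $\mu$ is a probability measure on the unitary parameters of $G'$. Since the spherical vector is smooth, $\mu$ has moments of all orders, and invariant differential operators may be applied under the integral. We may therefore compare Taylor coefficients in \eqref{binom}, and we get
\[
\int P_\lambda(z;m+\fhf)\,d\mu(z)=\frac{(2n-2)_\lambda}{(2n)_\lambda}\,P_\lambda(x;m+\thf).
\]
By Theorem \ref{moment}, $\mu$ agrees with $\sigma_x$ on polynomials. So by Lemma \ref{unique} the image of $\mu$ under $z\mapsto x\cup z$ is $\beta_{\hat x}$. By Lemma \ref{supp} the support of $\mu$ contains a point $x'\cup\{is_1,\ldots,is_e\}$. This point is unitary, and \eqref{red} gives $x'\in\UU_{m+1}$.

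If $m=1$ we restrict instead to $Sp(n,n)$. Put $y=x\cup\{\hf\}$. By \eqref{binom} and \eqref{stab} the measure now satisfies
\[
\int P_\lambda(z;\thf)\,d\mu(z)=\frac{(2n)_\lambda}{(2n+2)_\lambda}\,P_\lambda(x;\fhf)=\frac{(2n)_\lambda}{(2n+2)_\lambda}\,P_\lambda(y;\hf).
\]
So it agrees with $\sigma_y$ on polynomials. We have $y^\downarrow=x^\downarrow$, and for $t\ne\thf$ the hypothesis on $t$ also holds for $y$. We conclude as before.
\end{proof}

\section{Positivity on small $K$-types}\label{s:small}

\begin{theorem}\label{small}
Let $x\in\UU_m$ and $g=g_x$. Suppose that $t>1$ and $g(t)>g(|t-2|)$.
\begin{itemize}
\item[(a)] We have $g(t)=g(|t-2|)+1$.
\item[(b)] If $t<2$, the number of $x_i$ in $(2-t,t)$ is even. If $t>2$, the number of $x_i$ in $(t-2,t)$ is congruent to $g(t-2)$ modulo $2$.
\item[(c)] If $m\le1$, then $t\le\thf$ or $(m,t)=(1,\fhf)$.
\end{itemize}
\end{theorem}

\begin{proof}
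Let $G=Sp(p,q)$ with $p-q=m$ and $q\ge1$. Let $V=V_p\oplus V_q$ be the standard representation, where $\dim V_p=2p$ and $\dim V_q=2q$. Give $V$ an inner product invariant under the compact form of $G$. Normalize the Casimir element $C$ so that it acts on $V$ by $2(p+q)+1$. On $J(x)\otimes V$ consider the operator
\[
\Omega=\hf\bigl(C-C\otimes1-1\otimes C\bigr)=\Omega_{\mathfrak k}+\Omega_{\mathfrak p},
\]
and put $\Omega'=\Omega+p+q+\hf$.

\emph{Step 1: a resolvent.} For now let $x$ be any unitary parameter, real or not. Then $\Omega_{\mathfrak k}$ is symmetric and $\Omega_{\mathfrak p}$ is skew-symmetric. Let $r$ be $p$ or $q$, let $r'$ be the other one, and put $\kappa=r'-r+\hf$. The finite dimensional space
\[
\mathcal M=\operatorname{Hom}_K(V_r,J(x)\otimes V)
\]
involves only the $K$-types $1$, $\wedge_0^2V_r$ and $V_p\otimes V_q$ of $J(x)$. Indeed $S^2V_r$ has no vector fixed by the centralizer $Sp(1)^q\times Sp(m)$ of a Cartan subspace, so it does not occur in $J(x)$. The Casimir eigenvalues of the three $K$-types are $0$, $4r$ and $2p+2q+2$. So $\Omega_{\mathfrak k}$ acts on the corresponding parts of $\mathcal M$ by $0$, $-2r$ and $-2r'-1$.

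Let $e\in\mathcal M$ be the unit vector given by the spherical vector, and let $\Pi$ be the orthogonal projection onto $\C e$. Let $\theta$ be $1$ on $V_r$ and $-1$ on $V_{r'}$. We have shown that on $\mathcal M$
\[
\Omega'=Z+2r\Pi,\qquad Z=\Omega_{\mathfrak p}+\kappa\theta .
\]
Since $\theta$ anticommutes with $\Omega_{\mathfrak p}$, the operator $Z^2=\kappa^2+\Omega_{\mathfrak p}^2$ is symmetric, commutes with $\theta$, and is $\le\kappa^2$. Hence
\[
E(s)=2r\langle(s-Z^2)^{-1}e,e\rangle
\]
is the Stieltjes transform of a positive measure on $(-\infty,\kappa^2]$. As $\theta e=e$, we have $2r\langle(u-Z)^{-1}e,e\rangle=(u+\kappa)E(u^2)$. The formula for a rank one perturbation gives
\[
X(u):=1+2r\langle(u-\Omega')^{-1}e,e\rangle=\frac1{1-(u+\kappa)E(u^2)} .
\]
Define $Y=Y_r$ by $2uX=u-\kappa+(u+\kappa)Y$. Then
\begin{equation}\label{EY}
\frac1{E(u^2)}=\kappa+u\,\frac{Y(u)+1}{Y(u)-1}.
\end{equation}
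The left side is even in $u$, so $Y(u)Y(-u)=1$. Also $Y(u)=1+4r/u+O(u^{-2})$ at infinity. It follows that
\[
Y(u)=\prod_j\frac{u+u_j}{u-u_j},\qquad\sum_ju_j=2r,
\]
where the $u_j$ are the poles of $Y$.

\emph{Step 2: the poles.} Take $x$ imaginary and generic, so that $J(x)$ is a principal series. Then $J(x)\otimes V$ is a direct sum of principal series with distinct infinitesimal characters. These are obtained from that of $J(x)$ by raising $x_i+\hf$ by one, by lowering $x_i-\hf$ by one, or, if $m\ge1$, by raising the entry $m$ by one. On these summands $\Omega'$ acts by $1+x_i$, $1-x_i$ and $m+\hf$ respectively, and the last summand does not contain $V_q$.

So the poles of $Y$ are simple and lie among the points $1\pm x_i$, $-\kappa$ and, if $r=p>q$, the point $m+\hf$. Taking real parts in $\sum u_j=2r$ shows which of them occur. We find
\[
Y_q(u)=\prod_{i=1}^q\frac{(u+1)^2-x_i^2}{(u-1)^2-x_i^2},\qquad
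Y_p(u)=Y_q(u)\,\frac{(u+m+\hf)(u+m-\hf)}{(u-m-\hf)(u-m+\hf)} .
\]
The numbers $\langle\Omega'^ke,e\rangle$ are polynomials in $x$, so these formulas hold for all unitary $x$.

\emph{Step 3: positivity.} Suppose that $Y$ has a pole at $u=-w<0$. By \eqref{EY} the function $1/E$ is regular at $w^2$, with value $\kappa-w$. Since $E$ is positive on $(\kappa^2,\infty)$, we must have $w\le|\kappa|$. Differentiating \eqref{EY} gives
\[
(1/Y)'(-w)=(1/E)'(w^2)+\frac1{2w}>0,
\]
because $1/E$ is increasing between its poles. So the pole is simple and has positive residue.

Now let $x$ and $t$ be as in the theorem. Then $Y_q$ has a pole of order $g(t)-g(|t-2|)$ at $u=1-t$, which proves (a). At this point the $i$-th factor of $Y_q$ equals
\[
\frac{(t-2)^2-x_i^2}{t^2-x_i^2},
\]
and this is negative exactly when $|t-2|<x_i<t$. One factor with $x_i=t$ has positive residue. The other factors with $x_i=t$ pair off with those with $x_i=|t-2|$, and the product of each pair tends to $(2-t)/t$. This proves (b).

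For $m=0$, part (c) is the bound $t-1\le|\kappa|=\hf$. For $m=1$ we take $r=p$, so that again $|\kappa|=\hf$. The function $Y_p$ has a pole at $1-t$ unless $t=\thf$ or $t=\fhf$, and (c) follows.
\end{proof}

\section{Necessary conditions}

\begin{proposition}\label{nec}
Let $m\le1$. If $x\in\UU_m$, then the conditions of Theorem \ref{B} hold.
\end{proposition}

\begin{proof}
Put $g=g_x$, and let $x^{(j)}$ be the result of applying $\downarrow$ to $x$ a total of $j$ times. By Theorem \ref{res} it lies in $\UU_0$ or $\UU_1$. Its multiplicity function is $g(y+j)$ at $y>0$, and $g_*(j)$ at $0$. The letters (a), (b), (c) will refer to Theorem \ref{small}.

We first note that
\begin{equation}\label{mono}
g(a+2)\le g_*(a)\quad\text{for all }a\ge0,\text{ unless }(m,a)=(1,\hf).
\end{equation}
For $a\notin\Z$ this is (c) for $x$ and $t=a+2$. For $a\in\Z$ it is (c) for $x^{(a)}$ and $t=2$. In particular no arc has integer endpoints.

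\emph{Arcs with $2a\notin\Z$.} Write $a=k-\eps$ with $k\in\Z$ and $0<\eps<1$. By \eqref{mono} we have $b\in k+\eps+2\N$ and $g(k+\eps)\ge g(b)>g(a)$. Apply Theorem \ref{small} to $x^{(k-1)}$ and $t=1+\eps$. It shows that $\eps<\hf$, that $g(k+\eps)=g(a)+1$, and that $(k-\eps,k+\eps)$ contains an even number of the $x_i$.

It remains to show that $b=k+\eps$. Otherwise $g(k+2+\eps)=g(k+\eps)$. By Theorem \ref{res} the parameter $z=(x^{(k-1)}\setminus\{1+\eps\})^\downarrow$ lies in $\UU_0$ or $\UU_1$. It has $g_z(2+\eps)=g_z(\eps)+1$, which contradicts (c).

\emph{Arcs with $a\in\hf+\Z$.} For $y\in\hf+\N$ let $n(y)$ be the number of $x_i$ in $(y,y+1)$. Theorem \ref{small}, applied to $x^{(y-1/2)}$ and $t=\thf$, gives the following.
\begin{itemize}
\item[(I)] $g(y+1)\le g(y)+1$, and if equality holds then $n(y)$ is even.
\end{itemize}
Suppose that equality holds. Then $z=(x^{(y-1/2)}\setminus\{\thf\})^\downarrow$ lies in $\UU_1$ or $\UU_2$, and the values of $g_z$ at $\hf,\thf,\fhf$ are $g(y),g(y+2),g(y+3)$. Apply (b) to $z$ with $t=\thf$, and then with $t=\fhf$, using (I) at $y+2$ in the second case. We obtain:
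\begin{itemize}
\item[(II)] If $g(y+1)=g(y+2)=g(y)+1$, then $n(y+1)$ is even.
\item[(III)] If $g(y+1)=g(y+3)=g(y)+1$ and $g(y+2)=g(y)$, then $n(y+1)$ is even.
\end{itemize}

Let $(a,b)$ be an arc, and assume first that $a>\hf$ or $g(\fhf)\le g(\hf)$. By \eqref{mono} the difference $b-a$ is odd. For $a+2i<b$ we have
\[
g(a)\ge g(a+2i)\ge g(a+2i+1)-1\ge g(b)-1\ge g(a).
\]
So on the points $a,a+1,\ldots,b$ the function $g$ alternates between $g(a)$ and $g(a)+1$. This gives (U1), and (U3) follows from (I) and (III).

Finally assume that $a=\hf$ and $g(\fhf)>g(\hf)$, so that $m=1$. By (a) and (b) we have $g(\fhf)=g(\hf)+1$, and
\begin{equation}\label{par}
n(\hf)+n(\thf)+g(\thf)+g(\hf)\ \text{ is even}.
\end{equation}
By (I), $g(\thf)$ is $g(\hf)$ or $g(\hf)+1$. In the second case $n(\hf)$ and $n(\thf)$ are even by (I) and (II), contrary to \eqref{par}. So $g(\thf)=g(\hf)$, and (U2) is not required. Now $n(\thf)$ is even by (I), and then $n(\hf)$ is even by \eqref{par}. Moreover $(\thf,b)$ is an arc, to which the previous paragraph applies. Hence $(\hf,b)$ satisfies (U1) and (U3).
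\end{proof}

\section{Construction of unitary representations}

\subsection{Admissible lists}
Since signs are immaterial, we take the strings in this section to have center $\nu\ge0$. A string $[k]+\nu$, with endpoints $c\le d$, is \emph{half-integral} if $\nu\in\hf+\Z$, and \emph{large} if $\nu>1$. The \emph{core} of a large string is the interval
\[
[2-c,d]=[k+1-\nu,\ k-1+\nu].
\]
If $1<\nu<\thf$, the string has one \emph{gap}, the interior of its core. The gaps of a large half-integral string are the intervals $(j-\hf,j+\hf)$ in its core, where $j\ge1$ is an integer. Thus every gap has the form $(k-\eps,k+\eps)$ with $0<\eps\le\hf$. We say that a string \emph{lies in} this gap if it has length $k$ and its center satisfies $|\nu-1|<\eps$.

\begin{definition}
A finite list of strings is \emph{$m$-admissible} if the following hold.
\begin{itemize}
\item[(L1)] Each half-integral string has $c\le m+\thf$, and each other string has $\nu<\thf$.
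\item[(L2)] The cores of the large half-integral strings are pairwise disjoint. A string $[k]+(1+\eps)$ with $0<\eps<\hf$ is the only one in the list with length $k$ and $|\nu-1|=\eps$.
\item[(L3)] In each gap of a string of the list lie an even number of strings of the list.
\end{itemize}
\end{definition}

\begin{theorem}\label{main}
Let $m\le1$ and let $x$ be a real parameter. The following are equivalent.
\begin{enumerate}
\item $x\in\UU_m$.
\item $x$ satisfies the conditions of Theorem \ref{B}.
\item $x$ is the union of an $m$-admissible list.
\end{enumerate}
\end{theorem}

Proposition \ref{nec} shows that (1) implies (2). The other two implications occupy the rest of this section.

\begin{proof}[Proof that (2) implies (3)]
Put $g=g_x$. For each of the two cosets $\mathcal C$ of $2\Z$ in $\Z$, and each $i\ge1$, form the set
\[
\{y\in\mathcal C:y\ge0,\ g(y)\ge2i-1\}\cup\{y\in\mathcal C:y<0,\ g(-y)\ge2i\}.
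\]
By (U2) no arc has integer endpoints. So these sets, when non-empty, are strings with center $0$ or $1$.

From each pair $\pm\mathcal C$ of the remaining cosets of $2\Z$ in $\R$ choose one, and form the level sets $\{y\in\mathcal C:g(|y|)\ge i\}$. Together with the previous sets they have union $x$. By (U2), $g(|y|)$ is non-increasing in $|y|$ on each half of $\mathcal C$. So a non-empty level set is, up to sign, a string with $c<2$. The only exception occurs if $m=1$ and $g(\hf)=g(\thf)<g(\fhf)$, and then by (U1) exactly one level set is a string with $c=\fhf$.

For a large level set, $(|2-c|,d)$ is an arc. So (U2) gives (L1). Let $S\supseteq S'$ be level sets of $\mathcal C$ at levels $i<i'$. Then $g(|2-c|)<i$ and $g(d')>i$, so (U1) forces $d'<|2-c|$. This gives (L2).

Each gap is one of the components in (U3). A half-integral string has no points in a gap. For a string with $\nu<\thf$, the absolute values of its points that exceed $\hf$ are grouped in pairs placed symmetrically about integers, at distance at most $\hf$. The only exception is the largest point $k-1+\nu$, which is unpaired if $\nu>\hf$. So a string contributes an odd number of coordinates to a gap exactly when it lies in the gap. Thus (U3) gives (L3).
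\end{proof}

\subsection{Complementary series}
Let $x\in\UU_0$ be the union of a list of strings, and fix $k$. Call $\nu$ a \emph{wall} if $[k]+\nu$ or $[k]-\nu$ is linked with a string of the list.

\begin{proposition}\label{def}
Let $0\le\nu\le\nu'\le\thf$.
\begin{enumerate}
\item If there is no wall in $[0,\nu)$, then $x\cup([k]+\nu)\in\UU_0$.
\item If $\nu+\nu'\le2$ and there is no wall in $(\nu,\nu')$, then
\[
x\cup([k]+\nu)\cup([k]+\nu')\in\UU_0 .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\chi_s=\chi_{[k]+s}$, and let $A(s)$ be the operator from $\chi_s\rtimes J(x)$ to $\chi_{-s}\rtimes J(x)$. For real $s$ it defines an invariant Hermitian form. The module $J(x)$ is a subquotient of $\chi_{S_1}\times\cdots\times\chi_{S_l}\rtimes1$, where the $S_j$ are the strings of the list. So $A(s)$ is a subquotient of $R_{-s}^{-1}B(s)R_s$, where $R_s$ moves $\chi_s$ past all the $\chi_{S_j}$.

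By Lemma \ref{link} and Fact \ref{facts}(3), $A(s)$ is regular and invertible if $|s|<\thf$ and $s$ is not a wall. If $0$ is not a wall, then $A(0)=1$. In case (1) with $\nu>0$, continuity shows that $A(s)$ is positive definite for $0\le s<\nu$. The claim follows because $\UU_0$ is closed. For $\nu=0$ it is unitary induction.

In case (2), if $\nu=\nu'$ we use Fact \ref{facts}(2), unitary induction and closedness. Otherwise consider the Hermitian form on $\chi_s\times\chi_{s'}\rtimes J(x)$. Its operator is a composite of four operators, induced from $R([k]+s,[k]+s')$, $A(s)$, $R([k]+s',[k]-s)$ and $A(s')$. It is regular and invertible on the connected set
\[
\nu<s\le s'<\nu',\qquad s+s'<2 .
\]
At a point of this set with $s=s'$, the first operator is the identity and the third is positive definite, by Fact \ref{facts}(2). So the composite has the form $A^*RA$ with $R$ positive definite. The form is therefore positive definite on the whole set, whose closure contains $(\nu,\nu')$.
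\end{proof}

The string $[l]+\nu$ is linked with $[k]+s$ or $[k]-s$ if and only if one of the numbers $|\nu\pm s|-|k-l|$ lies in $2+\N$. For a list satisfying (L1), the walls in $[0,\thf)$ are therefore of two kinds:
\begin{itemize}
\item[(W1)] $s=2-\nu$, where $[k]+\nu$ is in the list and $\nu<\thf$;
\item[(W2)] $s=\hf$, where $(k-\hf,k+\hf)$ is a gap of a string in the list.
\end{itemize}

\subsection{Unipotent representations}

\begin{proposition}\label{unip}
Let $S_1,\ldots,S_l$ be large half-integral strings, with lengths $k_i$ and endpoints $c_i\le d_i$. Suppose that $d_{i+1}\le-c_i$ for $i<l$ and that $c_l\le\thf$. Then their union $x$ lies in $\UU_0$.
\end{proposition}

\begin{proof}
Put $a_{2i-1}=2d_i+2$ and $a_{2i}=2-2c_i$. These are odd integers with
\[
a_{2i-1}\ge a_{2i}+6,\qquad a_{2i}\ge a_{2i+1},\qquad a_{2i-1}+a_{2i}=4k_i .
\]
The infinitesimal character of $J(x)$ is the one attached to the nilpotent orbit of $\mathfrak{so}(4n+1,\C)$ with Jordan blocks $a_1,\ldots,a_{2l},1$. If $a_{2l}=-1$, the last two entries are omitted. By \cite{BV}, the maximal ideal with this infinitesimal character has associated variety $\overline{\mathcal O}$, where $\mathcal O\subset\mathfrak{sp}(4n,\C)$ is the dual orbit. The Young diagram of $\mathcal O$ has the columns
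\[
a_1-1,\quad a_2+1,\quad a_3-1,\quad\ldots,\quad a_{2l}+1 .
\]
By \cite{BMSZ}, every irreducible representation of $Sp(n,n)$ annihilated by this ideal is unitarizable. Any other primitive ideal with the same infinitesimal character has a larger variety. So it suffices to show that every element $X$ of the annihilator variety of $J(x)$ lies in $\overline{\mathcal O}$.

Fix $i$. By Section \ref{s:theta}, the representation $J(S_i)$ of $Sp(k_i,k_i)$ is the theta lift of the trivial representation of $SO^*(a_{2i}+1)$. So its annihilator variety consists of elements of square zero and rank at most $a_{2i}+1$ \cite{Pr1}. Now $J(x)$ is a subquotient of the representation induced from $J(S_i)$ and the characters $\chi_{S_j}$, $j\ne i$. Hence $X$ lies in the nilradical of the stabilizer of a flag in $\C^{4n}$ whose steps have the sizes $a_{2i-1}-1$, $a_{2i}+1$, and $2k_j$ twice for each $j\ne i$. For such an element, $\dim\ker X^t$ is at least the sum of any $t$ of these sizes. Therefore
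\[
\dim\ker X^{2i-1}\ge\sum_{j<i}4k_j+a_{2i-1}-1,\qquad\dim\ker X^{2i}\ge\sum_{j\le i}4k_j .
\]
As $i$ varies, these are the inequalities that define $\overline{\mathcal O}$.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof that (3) implies (1) for $m=0$]
We use induction on the number of coordinates of $x$, and distinguish three cases.

\emph{Case 1: some string lies in a gap.} Choose a shortest gap $I=(k-\eps,k+\eps)$ in which a string lies. By (L3) at least two strings lie in $I$. Take the two with the smallest values $\eps_1\le\eps_2$ of $|\nu-1|$. The second is not large. For otherwise $\eps_1<\eps_2$ by (L2), and the first string would lie in the gap of the second, which is shorter than $I$. So their centers are $\nu=1-\eps_2$ and $\nu'=1\pm\eps_1$, and we have $\hf<\nu\le\nu'$ and $\nu+\nu'\le2$.

Remove these two strings. A gap in which one of them lies has midpoint $k$ and is at least as long as $I$, so both lie in it. Hence the remaining list is $0$-admissible, and its union is unitary by induction. Its walls of type (W1) are at distance at least $\eps_2$ from $1$, so it has no wall in $(\nu,\nu')$. Proposition \ref{def}(2) shows that $x\in\UU_0$.

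\emph{Case 2: no string lies in a gap, and some string has center less than $\thf$.} Choose such a string $S=[k]+\nu$, taking one that is not large if possible. Remove it. The remaining list is $0$-admissible, and by Proposition \ref{def}(1) it suffices to check that it has no wall in $[0,\nu)$.

A wall of type (W2) would mean that $S$ lies in the gap $(k-\hf,k+\hf)$. A wall of type (W1) comes from a string $S'=[k]+\nu'$ with $\nu+\nu'>2$. If $S$ is not large, then $S'$ is large and $S$ lies in its gap. If $S$ is large, then so is $S'$ by the choice of $S$, and by (L2) one of the two lies in the gap of the other. All of these are excluded.

\emph{Case 3: all strings are large and half-integral.} Their cores are disjoint, so we can number them so that $d_{i+1}\le1-c_i$. If all these inequalities are strict, Proposition \ref{unip} applies.

Suppose that $d_{i+1}=1-c_i$ for some $i$. Then $S_i$ and $S_{i+1}$ lie in the same coset of $2\Z$. Their union is also the union of the string $S$ from $c_{i+1}$ to $d_i$ and the string $S'$ from $c_i$ to $d_{i+1}$. The core of $S$ is the convex hull of the two old cores, so replacing $S_i$ and $S_{i+1}$ by $S$ gives a $0$-admissible list. This list has no walls in $[0,\hf)$, and $S'$ has center $\hf$. We conclude by induction and Proposition \ref{def}(1).
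\end{proof}

\begin{proof}[Proof that (3) implies (1) for $m=1$]
Replace each string $[k]+\nu$ of a $1$-admissible list by $[k+1]+\nu$. This lowers $c$ by one and moves each core one unit to the right. The only gap that can be new is $(\hf,\thf)$, and no string lies in it because none has length $1$. So the new list is $0$-admissible, and its union $y$ lies in $\UU_0$.

If no string of the old list has $c=\fhf$, then $x=y^\downarrow$. Otherwise exactly one does, by (L2), and then no half-integral string of the old list has $c=\thf$. In the new list this one string contains $\thf$ but not $\pm\hf$. Every other half-integral string contains one of $\pm\hf$ and one of $\pm\thf$. So $g_y(\thf)=g_y(\hf)+1$ and $x=(y\setminus\{\thf\})^\downarrow$. In both cases Theorem \ref{res} gives $x\in\UU_1$.
\end{proof}

This completes the proof of Theorem \ref{main}, and with it that of Theorem \ref{B}.

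\section{The groups $SO^*(2N)$}\label{s:end}

\begin{proof}[Proof of Theorem \ref{A}]
For large $L$ the multiplicity function of $x\cup T_L$ agrees with $g$ up to $\max T_L$ and vanishes beyond it. Its arcs are thus the arcs $(a,b)$ of $g$ with $b\le\max T_L$. The points of $T_L$ lie in $\hf+\Z$, so they play no part in (U3). Now apply Proposition \ref{theta} and Theorem \ref{B} for all large $L$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
Use Proposition \ref{theta} and the list constructed in the proof of Theorem \ref{main}. Its only half-integral string is $T_L$. In the range of the coordinates of $x$, the gaps of $T_L$ are the intervals $(k-\hf,k+\hf)$ with $k\ge1$ if $N$ is even, and with $k\ge2$ if $N$ is odd. So (L1)--(L3) become the stated conditions. Conversely, adding $T_L$ to a list as in the corollary gives a $0$-admissible list.
\end{proof}

\begin{remark}
In rank one, Theorems \ref{A} and \ref{B} give Kostant's intervals $[0,\hf]$ for $SO^*(4)$ and $[0,\thf]$ for $SO^*(6)$ and $Sp(1,1)$. For $Sp(2,1)$ they give $[0,\thf]$ and the isolated point $\fhf$. In rank two, with $x_1\ge x_2\ge0$, the real unitary parameters are
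\begin{align*}
SO^*(8):&\quad\{x_1\le\hf\}\cup\{x_2\ge\hf,\ x_1+x_2\le2\}\cup\{(\fhf,\hf)\},\\
SO^*(10):&\quad\{x_1\le\thf,\ x_1+x_2\le2\}\cup\{x_1=\thf\}\cup\{(\tfrac72,\thf)\}.
\end{align*}
\end{remark}

\begin{remark}
Theorem \ref{D} and parts (a), (b) of Theorem \ref{small} give necessary conditions for all the groups $Sp(p,q)$. We do not obtain a classification when $p-q\ge2$. The hypothesis $m\le1$ enters through part (c), which is what forces the level sets in the proof of Theorem \ref{main} to be strings.
\end{remark}

\end{document}
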